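\documentclass{svjour3}
\smartqed
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{url}
\usepackage{cite}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}

\title{A Proper Isometric Embedding of Hyperbolic $n$-Space in Dimension $2n+2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Embedding Hyperbolic Space}
\institute{}
\maketitle

\begin{abstract}
Hyperbolic space $\Hy^n$ has local isometric embeddings in $\R^{2n-1}$ and in no smaller Euclidean space. Gromov conjectured that one more dimension suffices to embed it globally, properly and analytically. This was recently confirmed for $n=2$. For $n\geq3$, however, the known immersions in $\R^{2n}$ are infinite-to-one, and the known embeddings need $4n-4$ dimensions.
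In this work, we prove that $\Hy^n$ has a proper $C^\infty$ isometric embedding in $\R^{2n+2}$. The least embedding dimension is thus determined up to an additive constant: it lies between $2n-1$ and $2n+2$. We do not reach the conjectured value $2n$, and our embedding is not analytic.
The proof folds $\Hy^n$ into a region of bounded horospherical width. There, each change of winding frequency involves only finitely many dangerous translations, so that it can be performed in four dimensions by an exact twist of small amplitude.
As secondary results, we embed hyperbolic half-spaces properly in $\R^{2n+1}$, and a class of warped products of variable curvature in $\R^{2n+2}$.
\end{abstract}

\section{Introduction}
\label{intro}
How many Euclidean dimensions are needed to realize hyperbolic geometry? Hilbert \cite{hilbert} showed that three are not enough for the complete hyperbolic plane. In dimension $n$, Cartan \cite{cartan} proved that no open subset of $\Hy^n$ immerses isometrically in $\R^{2n-2}$, whereas small open subsets do embed in $\R^{2n-1}$. The whole space is expected not to immerse in $\R^{2n-1}$ \cite{moore}. In the opposite direction, Gromov \cite{gromov} conjectured that it has a proper real analytic isometric embedding in $\R^{2n}$.

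The difficulty is that horospheres expand exponentially, so they must be wound up at ever higher frequencies. Two families of constructions deal with this. The first is explicit and goes back to Blanu\v{s}a \cite{blanusa}, who embedded $\Hy^2$ in $\R^6$ by letting one circle fade out while a faster one fades in. Rozendorn \cite{rozendorn} used this device to immerse $\Hy^2$ in $\R^5$. In higher dimensions, Henke \cite{henke} obtained an immersion in $\R^{4n-3}$, and Henke and Nettekoven \cite{henkenettekoven} a proper embedding in $\R^{6n-6}$.

The second family corrects an approximate solution by an implicit function argument. Poznyak \cite{poznyak} immersed compact pieces of the hyperbolic plane in $\R^4$, and all closed surfaces were recently immersed there in \cite{openai}. Guimar\~aes \cite{guimaraes} then proved Gromov's conjecture for $n=2$, and immersed $\Hy^n$ smoothly in $\R^{2n}$ for every $n$. These immersions are periodic along each horosphere, hence neither injective nor proper. The best bound for embeddings that we know in the literature follows from his two-dimensional result: the identity
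\begin{equation*}
 dt^2+e^{2t}\sum_{j=1}^{n-1}dx_j^2=\sum_{j=1}^{n-1}\Big(\frac{dt^2}{n-1}+e^{2t}dx_j^2\Big)
\end{equation*}
places $\Hy^n$ in a product of $n-1$ rescaled hyperbolic planes, and thus in $\R^{4n-4}$. This is about twice the conjectured dimension.

The aim of this paper is to remove this factor two. We prove that \emph{for every $n\geq3$, $\Hy^n$ has a proper $C^\infty$ isometric embedding in $\R^{2n+2}$} (Theorem~\ref{thm:main}). This improves on $4n-4$ for every $n\geq4$, and by Cartan's theorem it is within three dimensions of the optimum. It falls short of Gromov's conjecture by two dimensions, and by being smooth instead of analytic.

Several ingredients come from earlier work. The fading circles are those of \cite{blanusa}, and adding a rank-one form to a metric by a fast rotation is Nash's twist \cite{nash}. Oscillations orthogonal to the velocity and acceleration of a transverse curve are used in \cite{openai,guimaraes}. From \cite{guimaraes} we take the plan of changing one circle at a time inside a four-dimensional subspace, and of making the change exact by the Nash--Moser theorem, with an inverse obtained by integration along parallels and corrections that are flat at the boundary. Hypersurfaces of constant curvature in $\Hy^n\times\R$, of which our folds are examples, are studied in \cite{manfiotojeiro}.

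What we add is the control of double points. One fold confines the problem to a bounded range of the horospherical coordinates, and a second fold, along an irrational hyperplane, records a linear form in these coordinates. After this, only finitely many translations can create a double point during a given change of frequency. We exclude them with a twisting theorem in which the prescribed family of curves stays fixed while the amplitude of the correction tends to zero.

Section~\ref{sec:twist} is devoted to the twisting theorem. In Section~\ref{sec:box} we iterate it to immerse a half-infinite box, and we locate the double points. Section~\ref{sec:fold} introduces the folds and concludes the proof. A point of functional analysis is deferred to the appendix.

\subsection{Notations and Assumptions}
Throughout, $n\geq3$ and $m=n-1$. All maps are $C^\infty$, up to the boundary when there is one. The Euclidean inner product is $\ip{\cdot}{\cdot}$, and the metric induced by a map $u$ with values in a Euclidean space is written $|du|^2$. We use the upper half-space model $\Hy^n=\{(x,y):x\in\R^m,\ y>0\}$. With $y=e^{-t}$, its metric is
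\begin{equation*}
 g=\frac{|dx|^2+dy^2}{y^2}=dt^2+e^{2t}|dx|^2 .
\end{equation*}
Recall that a proper injective immersion is an embedding with closed image.

A function is \emph{flat} on a set if it vanishes there together with all its derivatives. For a function $k$ of $\theta\in\T=\R/2\pi\Z$, and possibly of other variables, $\overline k$ is its mean in $\theta$, and $Ik$ is the primitive in $\theta$ of $k-\overline k$ that has mean zero.

\subsection{The Nash--Moser theorem}
\label{sec:nm}
Our analytic tool is the following statement, for which we use the terminology of \cite{hamilton}.

\begin{theorem}[{\cite[Part III, Theorem 1.1.3]{hamilton}}]
\label{thm:nm}
Let $F,G$ be tame Fr\'echet spaces, $\mathcal U\subset F$ an open set and $P:\mathcal U\to G$ a smooth tame map. Suppose that the derivatives $DP(f)$, $f\in\mathcal U$, have linear right inverses that form a smooth tame map $\mathcal U\times G\to F$. Then $P$ is locally surjective: the image of any neighborhood of $f\in\mathcal U$ contains a neighborhood of $P(f)$.
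\end{theorem}

We apply it on $K=[\tau_0,\tau_1]\times[-1,1]\times\T$, with coordinates $(\tau,x,\theta)$. Let $\E\subset C^\infty(K)$ be the space of functions that are flat on $\{\tau=\tau_0\}\cup\{\tau=\tau_1\}$, graded by the $C^k$ norms. It is a tame space, as we check in Appendix~\ref{appendix}.

\section{Twisting a family of curves}
\label{sec:twist}
In this section $x$ is a single real variable. A map $\gamma:[\tau_0,\tau_1]\times[-1,1]\to\R^4$ is called \emph{admissible} if
\begin{itemize}
 \item $\ip{\gamma_\tau}{\gamma_x}=0$ everywhere;
 \item $\gamma_x$ and $\gamma_{xx}$ are linearly independent everywhere;
 \item for $i=0,1$, there is a linear $2$-plane $\Pi_i$ that contains $\gamma(\tau,x)$ for all $x$ and all $\tau$ close to $\tau_i$.
\end{itemize}
It need not be an immersion. We want to add exactly $d\tau^2$ to $|d\gamma|^2$ by a uniformly small perturbation, which at each end reduces to a circular motion in $\Pi_i^\perp$.

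\subsection{Elementary Construction}
\label{sec:elem}
The perturbation will have the form $\varepsilon U(\tau,x,\tau/\varepsilon)$ with $U:K\to\R^4$. A first approximation $U^0$ is built in three steps.
\begin{enumerate}
 \item Let $N=\{\gamma_x,\gamma_{xx}\}^\perp$. This plane bundle over a rectangle has an orthonormal frame $(e_1,e_2)$. Near $\tau=\tau_i$ we have $N=\Pi_i^\perp$, and the frame differs from a constant one by a rotation whose angle is a smooth real function. Rotating back by a cut-off of this angle, we may assume that the frame is constant near each end. We use it to identify $N$ with $\C$.
 \item Let $p$ be the orthogonal projection of $\gamma_\tau$ on $N$, and set $R=\sqrt{1+|p|^2}$ and $a=p/R$, so that $|a|<1$. With $a^*$ the complex conjugate of $a$, the map
 \begin{equation*}
  M(\theta)=\frac{e^{i\theta}+a}{1+a^*e^{i\theta}}
 \end{equation*}
 is a regular parametrization of the unit circle. Its mean is $a$, by the mean value property of holomorphic functions. Hence $\tilde U=I(RM)$ takes values in $N$, has mean zero, and satisfies $\tilde U_\theta=RM-p$. The relation $|p+\tilde U_\theta|^2=R^2$ reads
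 \begin{equation}
  2\ip{\gamma_\tau}{\tilde U_\theta}+|\tilde U_\theta|^2=1. \label{eq:speed}
 \end{equation}
 In particular, the mean of $|\tilde U_\theta|^2$ is $1$.
 \item Shift the phase by setting
 \begin{equation*}
  U^0(\tau,x,\theta)=\tilde U\big(\tau,x,\theta+\phi(\tau,x)\big),\qquad
  \phi(\tau,x)=-\int_0^x\overline{\ip{\tilde U_\theta}{\tilde U_x}}(\tau,\xi)\,d\xi .
 \end{equation*}
 Then $U^0$ still takes values in $N$, has mean zero and satisfies \eqref{eq:speed}. Moreover,
 \begin{equation}
  \overline{\ip{U^0_\theta}{U^0_x}}=\overline{\ip{\tilde U_\theta}{\tilde U_x}}+\phi_x=0. \label{eq:phase}
 \end{equation}
\end{enumerate}
Near each end, $p=0$ and the frame is constant. Thus $\tilde U_x=0$ and $\phi=0$ there, and
\begin{equation}
 U^0=\sin\theta\,e_1-\cos\theta\,e_2\qquad\text{for $\tau$ close to $\tau_0$ or $\tau_1$.} \label{eq:ends}
\end{equation}

\subsection{Two-scale equations}
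For $\varepsilon\in\R$ and $U:K\to\R^4$, define
\begin{equation*}
 D=\partial_\theta+\varepsilon\partial_\tau,\qquad T=\gamma_\tau+DU,\qquad X=\gamma_x+\varepsilon U_x .
\end{equation*}
When $\varepsilon\neq0$, the partial derivatives of $\gamma+\varepsilon U(\tau,x,\tau/\varepsilon)$ are $T$ and $X$, evaluated at $\theta=\tau/\varepsilon$. For all $\varepsilon$ we have
\begin{equation}
 DX=\varepsilon T_x. \label{eq:mixed}
\end{equation}
Some of the isometry equations degenerate at $\varepsilon=0$, and we divide them by $\varepsilon$. Let $B=\ip{U_\tau}{\gamma_x}+\ip{T}{U_x}$, and define $\Phi(\varepsilon,U)=(\Phi_1,\Phi_2,\Phi_3)$ by
\begin{align*}
 \Phi_1&=\tfrac12\big(|T|^2-|\gamma_\tau|^2-1\big),\\
 \Phi_2&=\ip{\gamma_x}{U_x}+\tfrac\varepsilon2|U_x|^2,\\
 \Phi_3&=\ip{U_\theta}{\gamma_x}+\varepsilon(B-\overline B)+\overline B .
\end{align*}
Write $\Lambda_\varepsilon k=k-\overline k+\varepsilon\overline k$. Since $\ip{\gamma_\tau}{\gamma_x}=0$ and $\overline{\Phi_3}=\overline B$, we get
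\begin{equation}
 |T|^2=|\gamma_\tau|^2+1+2\Phi_1,\qquad
 |X|^2=|\gamma_x|^2+2\varepsilon\Phi_2,\qquad
 \ip TX=\Lambda_\varepsilon\Phi_3 . \label{eq:metric}
\end{equation}
It is therefore enough to solve $\Phi(\varepsilon,U)=0$ for some small $\varepsilon>0$.

\begin{lemma}
\label{lemma:approx}
We have $\Phi(0,U^0)=0$. Moreover, $\Phi(\varepsilon,U^0+W)\in\E^3$ for all $\varepsilon\in\R$ and $W\in\E^4$.
\end{lemma}

\begin{proof}
Take $(\varepsilon,U)=(0,U^0)$. Then $\Phi_1=0$ by \eqref{eq:speed}. As $U^0$ takes values in $N$,
\begin{equation*}
 \Phi_2=\partial_x\ip{\gamma_x}{U^0}-\ip{\gamma_{xx}}{U^0}=0,\qquad \ip{U^0_\theta}{\gamma_x}=0 .
\end{equation*}
As $U^0$ has mean zero, $\overline B=\overline{\ip{U^0_\theta}{U^0_x}}$, which vanishes by \eqref{eq:phase}. Thus $\Phi_3=0$.

Near the ends, \eqref{eq:ends} shows that $U^0_\tau=U^0_x=0$ and that $U^0_\theta$ is a unit vector orthogonal to $\gamma_\tau$ and $\gamma_x$. Hence $\Phi(\varepsilon,U^0)$ vanishes there for every $\varepsilon$. Adding a flat $W$ changes $\Phi$ by flat functions.
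\qed
\end{proof}

\subsection{Linearization and exact solution}
Let $L_{\varepsilon,W}$ be the derivative of $U\mapsto\Phi(\varepsilon,U)$ at $U^0+W$. The next lemma reduces its inversion to an ordinary differential equation in $x$ that remains regular at $\varepsilon=0$.

\begin{lemma}
\label{lemma:inverse}
For $(\varepsilon,W)$ in a neighborhood $\mathcal U$ of $(0,0)$ in $\R\times\E^4$, the operators $L_{\varepsilon,W}:\E^4\to\E^3$ have linear right inverses that form a smooth tame map $\mathcal U\times\E^3\to\E^4$.
\end{lemma}

\begin{proof}
At $(\varepsilon,U)=(0,U^0)$, the vectors $X=\gamma_x$ and $X_x=\gamma_{xx}$ span $N^\perp$. The projections of $T$ and $DT$ on $N$ are $RM$ and $RM_\theta$, evaluated at $\theta+\phi$, which are nonzero and orthogonal. Therefore $(T,X,DT,X_x)$ is a basis of $\R^4$ at every point of $K$. By compactness, this persists when $|\varepsilon|+\|W\|_{C^2}$ is small. Write
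\begin{equation*}
 T_x=c_1T+c_2X+c_3DT+c_4X_x .
\end{equation*}
We choose $\mathcal U$ so that, in addition, $1-4\varepsilon c_3c_4\geq\frac12$ on $K$.

A variation $V$ of $U$ is determined by the four functions
\begin{equation*}
 \alpha=\ip VT,\qquad\beta=\ip VX,\qquad\mu=\ip V{DT},\qquad\nu=\ip V{X_x},
\end{equation*}
and these can be prescribed freely. Let $(\dot\Phi_1,\dot\Phi_2,\dot\Phi_3)=L_{\varepsilon,W}V$. Using \eqref{eq:metric} and \eqref{eq:mixed} for the last line, we obtain
\begin{align}
 \dot\Phi_1&=\ip T{DV}=D\alpha-\mu,\nonumber\\
 \dot\Phi_2&=\ip X{V_x}=\beta_x-\nu,\nonumber\\
 \Lambda_\varepsilon\dot\Phi_3&=\ip{DV}X+\varepsilon\ip T{V_x}
   =D\beta+\varepsilon\big(\alpha_x-2\ip V{T_x}\big). \label{eq:lin}
\end{align}
Given $h=(h_1,h_2,h_3)\in\E^3$, let $\eta=Ih_3$ and set
\begin{equation}
 \beta=\eta+2\varepsilon c_3\alpha,\qquad\mu=D\alpha-h_1,\qquad\nu=\beta_x-h_2, \label{eq:ansatz}
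\end{equation}
where $\alpha$ is still to be chosen. Then $\dot\Phi_1=h_1$ and $\dot\Phi_2=h_2$. Furthermore,
\begin{align*}
 D\beta&=h_3-\overline{h_3}+\varepsilon\big(\eta_\tau+2(Dc_3)\alpha+2c_3D\alpha\big),\\
 \ip V{T_x}&=c_1\alpha+c_2\beta+c_3(D\alpha-h_1)+c_4(\beta_x-h_2).
\end{align*}
The two terms containing $D\alpha$ cancel in \eqref{eq:lin}. Consequently $\Lambda_\varepsilon\dot\Phi_3=\Lambda_\varepsilon h_3$ as soon as
\begin{equation}
 A_1\alpha_x+A_0\alpha=S, \label{eq:ode}
\end{equation}
where
\begin{align*}
 A_1&=1-4\varepsilon c_3c_4,\\
 A_0&=2Dc_3-2c_1-4\varepsilon c_2c_3-4\varepsilon c_4\partial_xc_3,\\
 S&=\overline{h_3}-\eta_\tau+2c_2\eta+2c_4\eta_x-2c_3h_1-2c_4h_2 .
\end{align*}
We solve \eqref{eq:ode}, with $\tau$ and $\theta$ as parameters, by
\begin{equation}
 \alpha=e^{-b}\int_0^xe^{b}\,\frac S{A_1}\,d\xi,\qquad b=\int_0^x\frac{A_0}{A_1}\,d\xi . \label{eq:alpha}
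\end{equation}
The space $\E$ is stable under differentiation, multiplication by smooth functions, integration in $x$, the mean and $I$. Hence $S,\alpha,\beta,\mu,\nu\in\E$ and $V\in\E^4$.

Formulas \eqref{eq:ansatz} and \eqref{eq:alpha} express $V$ through finitely many of the operations listed in Appendix~\ref{appendix}. So $(\varepsilon,W,h)\mapsto V$ is smooth tame, and it is linear in $h$. For $\varepsilon\neq0$ the operator $\Lambda_\varepsilon$ is injective, and we conclude that $L_{\varepsilon,W}V=h$. This identity extends to $\varepsilon=0$ by continuity.
\qed
\end{proof}

We can now state the first main result of the paper.

\begin{theorem}
\label{thm:twist}
Let $\gamma$ be admissible and $\delta>0$. There is a map $v:[\tau_0,\tau_1]\times[-1,1]\to\R^4$ such that $|v|\leq\delta$ and
\begin{equation*}
 |d(\gamma+v)|^2=|d\gamma|^2+d\tau^2 .
\end{equation*}
Moreover, for $i=0,1$ there is a unit speed curve $\zeta_i:\R\to\Pi_i^\perp$ such that $v(\tau,x)-\zeta_i(\tau)$ is flat on $\{\tau=\tau_i\}$.
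\end{theorem}

\begin{proof}
By Lemma~\ref{lemma:approx}, $P(\varepsilon,W)=\big(\varepsilon,\Phi(\varepsilon,U^0+W)\big)$ is a smooth tame map from $\mathcal U$ to $\R\times\E^3$, with $P(0,0)=(0,0)$. If $L^{-1}_{\varepsilon,W}$ denotes the right inverse of Lemma~\ref{lemma:inverse}, then
\begin{equation*}
 (e,h)\mapsto\big(e,\,L^{-1}_{\varepsilon,W}(h-e\,\partial_\varepsilon\Phi)\big)
\end{equation*}
is a smooth tame family of right inverses of $DP$. By Theorem~\ref{thm:nm}, for every small $\varepsilon>0$ there is $W\in\E^4$ with $\|W\|_{C^0}\leq1$ and $\Phi(\varepsilon,U^0+W)=0$. Set
\begin{equation*}
 v(\tau,x)=\varepsilon\,(U^0+W)(\tau,x,\tau/\varepsilon).
\end{equation*}
The identity between metrics follows from \eqref{eq:metric}, and $|v|\leq\varepsilon(\|U^0\|_{C^0}+1)\leq\delta$ for $\varepsilon$ small enough. Finally, by \eqref{eq:ends} and the flatness of $W$, we may take $\zeta_i(\tau)=\varepsilon\sin(\tau/\varepsilon)e_1-\varepsilon\cos(\tau/\varepsilon)e_2$, where $(e_1,e_2)$ is the constant frame near $\tau_i$.
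\qed
\end{proof}

\begin{remark}
\label{rk:bounded}
Even if $\gamma$ is periodic in $x$, the map $v$ need not be. Both the phase $\phi$ and the solution \eqref{eq:alpha} are primitives in $x$, and no periodicity condition is imposed on them. This is one of two places where we need $x$ to range in a bounded interval. The other is the finiteness of the sets $\mathcal D_s$ below.
\end{remark}

\section{Immersion of a half-infinite box}
\label{sec:box}
We now iterate the twist to immerse the region
\begin{equation*}
 \Omega=\{t\geq0,\ x\in[-1,1]^m\}\subset\Hy^n
\end{equation*}
in $\C^n=\R^{2n}$. We fix a linear form $\ell(x)=\sum_j\ell_jx_j$ of norm one whose coefficients are linearly independent over $\Q$. Thus
\begin{equation}
 \Delta\in(2\pi\Q)^m\ \text{ and }\ \ell(\Delta)=0\quad\Longrightarrow\quad\Delta=0. \label{eq:irrational}
\end{equation}
Indices are read cyclically. For an integer $s\geq1$, $x_s$ is the coordinate of $x\in\R^m$ of index $s$ modulo $m$, and $E_s$ is the standard basis vector of $\C^n$ of index $s$ modulo $n=m+1$.

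\subsection{A relay of circles}
Divide $[0,\infty)$ into the intervals
\begin{equation*}
 I_s=[3s-3,\,3s-1],\qquad J_s=[3s-1,\,3s],\qquad s\geq1 .
\end{equation*}
Let $\vartheta:\R\to[0,\frac\pi2]$ be smooth, equal to $0$ on $(-\infty,\frac14]$ and to $\frac\pi2$ on $[\frac34,\infty)$. For $t\geq0$, put $\vartheta_s(t)=\vartheta(t-3s+1)$ when $s\in\Z$, and $\chi_s=\sin\vartheta_{s-m}\cos\vartheta_s$ when $s\geq1$. Each $\chi_s$ has compact support, and
\begin{itemize}
 \item on $I_s$, we have $\chi_s=\dots=\chi_{s+m-1}=1$, and all other $\chi_r$ vanish;
 \item on $J_s$, we have $\chi_s=\cos\vartheta_s$, $\chi_{s+m}=\sin\vartheta_s$ and $\chi_{s+1}=\dots=\chi_{s+m-1}=1$, and all other $\chi_r$ vanish.
\end{itemize}
Choose positive integers $k_s$ so large that $a_s(t)=e^t\chi_s(t)/k_s$ satisfies $|a_s|,|a_s'|\leq\frac1{10n}$, and define
\begin{equation*}
 \Gamma(t,x)=\sum_{s\geq1}a_s(t)\,e^{ik_sx_s}E_s .
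\end{equation*}
During $J_s$, the coordinate $x_s=x_{s+m}$ is handed over from circle number $s$ to circle number $s+m$. On each interval, the circles that are present lie in distinct complex coordinate lines. Since $\sum_{s\equiv j\ (\mathrm{mod}\ m)}\chi_s^2=1$ for each $j$,
\begin{equation}
 g=|d\Gamma|^2+d\tau^2,\qquad\tau(t)=\int_0^t\sigma,\qquad
 \sigma=\Big(1-\sum_s(a_s')^2\Big)^{1/2}\in[\tfrac9{10},1]. \label{eq:defect}
\end{equation}
On $I_s$ the line $\C E_{s+m}$ is unused, and a plane curve in it supplies the missing term $d\tau^2$. On $J_s$ no line is free, and this is where Theorem~\ref{thm:twist} is needed.

\subsection{Correction of the metric}
\label{sec:correction}
\paragraph{On the intervals $J_s$.} Consider
\begin{equation*}
 \gamma_s(t,\xi)=a_s(t)e^{ik_s\xi}E_s+a_{s+m}(t)e^{ik_{s+m}\xi}E_{s+m},\qquad t\in J_s,
\end{equation*}
with values in $\C E_s\oplus\C E_{s+m}\cong\R^4$. Its first and second derivatives in $\xi$ are nonzero and orthogonal, and $\ip{\partial_t\gamma_s}{\partial_\xi\gamma_s}=0$. As a function of $(\tau,\xi)$ with $|\xi|\leq1$, it is thus admissible, with $\Pi_0=\C E_s$ and $\Pi_1=\C E_{s+m}$.

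To decide how small the twist must be, we list the translations that are detected neither by $\ell$ nor by the other circles:
\begin{equation*}
 \mathcal D_s=\Big\{\Delta\in[-2,2]^m\setminus\{0\}:\ \ell(\Delta)=0,\ \ \Delta_r\in\tfrac{2\pi}{k_r}\Z\ \text{ for } s<r<s+m\Big\}.
\end{equation*}
This set is finite, because $\ell(\Delta)=0$ determines $\Delta_s$ from the other coordinates. By \eqref{eq:irrational}, $\Delta_s\notin2\pi\Q$ for $\Delta\in\mathcal D_s$. Now
\begin{equation*}
 |\gamma_s(t,\xi+\Delta_s)-\gamma_s(t,\xi)|^2
 =4a_s^2\sin^2\frac{k_s\Delta_s}2+4a_{s+m}^2\sin^2\frac{k_{s+m}\Delta_s}2 .
\end{equation*}
Both sines are nonzero, and $a_s,a_{s+m}$ have no common zero on $J_s$. Hence we can choose $0<\delta_s\leq2^{-s}/(10n)$ such that
\begin{equation}
 |\gamma_s(t,\xi+\Delta_s)-\gamma_s(t,\xi)|>2\delta_s\qquad
 \text{for all } t\in J_s,\ \xi\in\R,\ \Delta\in\mathcal D_s . \label{eq:margin}
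\end{equation}
Let $v_s(t,\xi)$ be the map given by Theorem~\ref{thm:twist} for $\gamma_s$ and $\delta_s$. At the left end of $J_s$, it agrees to infinite order with a curve of speed $\sigma(t)$ in $\C E_{s+m}$. At the right end, the same holds with a curve in $\C E_s=\C E_{(s+1)+m}$. These are the lines left unused on $I_s$ and on $I_{s+1}$ respectively.

\paragraph{On the intervals $I_s$.} Choose a smooth function $\psi_s:I_s\to\R$ such that, near each endpoint of $I_s$ other than $t=0$, the vector $\sigma e^{i\psi_s}E_{s+m}$ is the velocity of the curve just described. This only prescribes germs at the endpoints, so we may also require that $\psi_s=0$ outside a set of length $2^{-s}/10$.

\paragraph{Gluing.} Let $v:\Omega\to\C^n$ be the continuous map with $v(0,x)=0$ such that
\begin{align*}
 v(t,x)&=\text{const}+\int_{3s-3}^t\sigma e^{i\psi_s}\,dt'\,E_{s+m} &&\text{for } t\in I_s,\\
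 v(t,x)&=\text{const}+v_s(t,x_s) &&\text{for } t\in J_s .
\end{align*}
The constants can be matched because $v_s$ does not depend on $x$ at the ends of $J_s$. All derivatives then agree at the junctions, so $v$ is smooth. We set $u=\Gamma+v$.

\subsection{Double points}

\begin{theorem}
\label{thm:box}
The map $u:\Omega\to\R^{2n}$ is a proper isometric immersion. If $u(t,x)=u(t',x')$, then $t=t'$. If in addition $\ell(x)=\ell(x')$, then $x=x'$.
\end{theorem}

\begin{proof}
On $I_s$, the map $v$ moves at speed $\sigma$ in a line in which $\Gamma$ has no component. On $J_s$, it only varies in $\C E_s\oplus\C E_{s+m}$, where the component of $\Gamma$ is $\gamma_s(t,x_s)$ and Theorem~\ref{thm:twist} applies. In both cases $|du|^2=|d\Gamma|^2+d\tau^2$, which is $g$ by \eqref{eq:defect}.

Next we compare the height $h(z)=\operatorname{Re}(z_1+\dots+z_n)$ of $u$ with the nondecreasing function
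\begin{equation*}
 H(t)=\int_{[0,t]\cap\bigcup_sI_s}\sigma .
\end{equation*}
At most $n$ circles are present at a time, so $|h(\Gamma)|\leq\frac1{10}$. The set where $\psi_s\neq0$ contributes at most $2\cdot2^{-s}/10$ to $|h(v)-H|$. The interval $J_s$ contributes at most $2\sqrt n\,\delta_s\leq2\cdot2^{-s}/10$. Summing over $s$ gives
\begin{equation}
 |h(u(t,x))-H(t)|\leq\tfrac12 . \label{eq:height}
\end{equation}
As $H(t)\to\infty$ and $x$ ranges in a compact set, $u$ is proper.

Suppose now that $u(t,x)=u(t',x')$ with $t\leq t'$. By \eqref{eq:height}, $H(t')-H(t)\leq1$. Since $H$ increases by at least $\frac95$ on each $I_r$, the interval $[t,t']$ contains none of them. It is therefore contained in $I_s\cup J_s\cup I_{s+1}$ for some $s$. On this union $\chi_{s+1}=1$, and $v$ varies only in $\C E_s\oplus\C E_{s+m}$, which is orthogonal to $\C E_{s+1}$; both facts use $m\geq2$. The coordinate of $u$ along $E_{s+1}$ is thus
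\begin{equation*}
 c+\frac{e^t}{k_{s+1}}\,e^{ik_{s+1}x_{s+1}},
\end{equation*}
with a single constant $c$ on the whole union. Its distance to $c$ determines $t$, so $t=t'$.

Finally, suppose also that $\Delta=x'-x$ satisfies $\ell(\Delta)=0$. If $t\in I_s$, then $v$ does not depend on $x$, so $e^{ik_r\Delta_r}=1$ for $s\leq r<s+m$, and $\Delta=0$ by \eqref{eq:irrational}. If $t\in J_s$, we still have $e^{ik_r\Delta_r}=1$ for $s<r<s+m$, so that $\Delta\in\mathcal D_s\cup\{0\}$. The two remaining coordinates of $u$ give
\begin{equation*}
 |\gamma_s(t,x_s+\Delta_s)-\gamma_s(t,x_s)|=|v_s(t,x'_s)-v_s(t,x_s)|\leq2\delta_s .
\end{equation*}
By \eqref{eq:margin}, $\Delta\notin\mathcal D_s$, and therefore $\Delta=0$.
\qed
\end{proof}

\section{Folding hyperbolic space}
\label{sec:fold}
Two tasks remain: to record the value of $\ell$, and to bring all of $\Hy^n$ inside $\Omega$. The same construction performs both, each time at the cost of one dimension.

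\subsection{The elementary fold}
Let $P\subset\Hy^n$ be a totally geodesic hyperplane, with a chosen positive side. The signed distance $\rho$ to $P$ and the nearest point projection $q\in P$ identify $\Hy^n$ with $\R\times P$, and
\begin{equation}
 g=d\rho^2+\cosh^2\!\rho\;g_P , \label{eq:fermi}
\end{equation}
where $(P,g_P)$ is isometric to $\Hy^{n-1}$. More generally, for a positive function $\varphi$ on $\R$, let $M_\varphi$ be $\R\times P$ with the metric $g_\varphi=dr^2+\varphi(r)^2g_P$. We assume that for some constant $\kappa>0$,
\begin{equation}
 \kappa\varphi\geq2\qquad\text{and}\qquad2|\varphi'|\leq\kappa\varphi . \label{eq:kappa}
\end{equation}
By \eqref{eq:fermi}, $\Hy^n$ itself is the case $\varphi=\cosh$, and we can then take $\kappa=2$. Define $F:M_\varphi\to\Hy^n$ and $w:M_\varphi\to\R$ by
\begin{equation*}
 F(r,q)=\big(\operatorname{arcosh}(\kappa\varphi(r)),\,q\big),\qquad
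 w(r,q)=\int_0^r\Big(1-\frac{\varphi'^2}{\kappa^2\varphi^2-1}\Big)^{1/2}dr' .
\end{equation*}

\begin{lemma}
\label{lemma:fold}
The map $(F,w):M_\varphi\to\Hy^n\times\R$ is smooth, injective and proper, and
\begin{equation*}
 g_\varphi=\kappa^{-2}F^*g+dw^2 .
\end{equation*}
Moreover, $F$ takes values on the positive side of $P$, and the distance from $F(r,q)$ to $P$ is determined by $w(r,q)$.
\end{lemma}

\begin{proof}
By \eqref{eq:kappa}, the function $\rho=\operatorname{arcosh}(\kappa\varphi)$ is smooth and positive, and
\begin{equation*}
 \frac{\rho'^2}{\kappa^2}=\frac{\varphi'^2}{\kappa^2\varphi^2-1}\leq\frac{\varphi'^2}{\frac34\kappa^2\varphi^2}\leq\frac13 .
\end{equation*}
Hence $r\mapsto w$ is a diffeomorphism of $\R$. Thus $r$ is a continuous function of $w$, while $q$ is the projection of $F$ on $P$. This proves injectivity, properness and the last assertion. Finally, \eqref{eq:fermi} gives $\kappa^{-2}F^*g=\kappa^{-2}\rho'^2dr^2+\varphi^2g_P$, and $dw^2=(1-\kappa^{-2}\rho'^2)\,dr^2$.
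\qed
\end{proof}

\subsection{Embedding a half-space}
All closed half-spaces of $\Hy^n$ are isometric to $\mathcal B=\{(x,y)\in\Hy^n:|x|^2+y^2\leq1\}$, which is contained in $\Omega$.

\begin{theorem}
\label{thm:half}
There is a proper $C^\infty$ isometric embedding $\Theta:\mathcal B\to\R^{2n+1}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lemma:fold} with $\varphi=\cosh$, $\kappa=2$ and the vertical hyperplane $P=\{\ell(x)=0\}$, identifying $M_\varphi$ with $\Hy^n$ by \eqref{eq:fermi}. The signed distance to $P$ is given by
\begin{equation}
 \sinh\rho=\frac{\ell(x)}y=e^t\ell(x). \label{eq:dist}
\end{equation}
The map $F$ preserves each geodesic orthogonal to $P$. These geodesics are the half-circles on which $\ell(x)^2+y^2$ and the orthogonal projection of $x$ on $\ker\ell$ are constant. Therefore $F$ preserves $|x|^2+y^2$, and $F(\mathcal B)\subset\mathcal B\subset\Omega$. We can thus define on $\mathcal B$
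\begin{equation*}
 \Theta=\big(\tfrac12\,u\circ F,\ w\big).
\end{equation*}
Its induced metric is $\frac14F^*g+dw^2=g$. It is proper because $\mathcal B$ is closed and both $(F,w)$ and $u$ are proper.

Suppose that two points have the same image under $\Theta$, and let $(t,x)$, $(t',x')$ be their images under $F$. As $u(t,x)=u(t',x')$, Theorem~\ref{thm:box} gives $t=t'$. As the values of $w$ agree, Lemma~\ref{lemma:fold} and \eqref{eq:dist} give $e^t\ell(x)=e^{t'}\ell(x')$. Hence $\ell(x)=\ell(x')$, and Theorem~\ref{thm:box} gives $x=x'$. The two points have the same image under $(F,w)$, so they coincide.
\qed
\end{proof}

\subsection{Embedding the whole space}

\begin{theorem}
\label{thm:main}
For every $n\geq3$, the hyperbolic space $\Hy^n$ has a proper $C^\infty$ isometric embedding in $\R^{2n+2}$. More generally, so does $\R\times\Hy^{n-1}$ with any smooth metric $dr^2+\varphi(r)^2g_{\Hy^{n-1}}$ such that $\inf\varphi>0$ and $\sup|\varphi'|/\varphi<\infty$.
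\end{theorem}

\begin{proof}
The assumptions mean that \eqref{eq:kappa} holds for $\kappa$ large enough. Apply Lemma~\ref{lemma:fold} to the unit hemisphere $P=\partial\mathcal B$, with $\mathcal B$ as its positive side. Then $F$ takes values in $\mathcal B$, and we define
\begin{equation*}
 \Psi=\big(\kappa^{-1}\,\Theta\circ F,\ w\big):M_\varphi\to\R^{2n+1}\times\R .
\end{equation*}
We have $|d\Psi|^2=\kappa^{-2}F^*g+dw^2=g_\varphi$. Since $(F,w)$ and $\Theta$ are injective and proper, so is $\Psi$. The case $\varphi=\cosh$ is that of $\Hy^n$.
\qed
\end{proof}

\begin{remark}
The case $n=2$ was excluded only because the proof of Theorem~\ref{thm:box} reads $t$ on a circle that takes no part in the current exchange. For $\Hy^2$, a stronger result is \cite[Theorem A]{guimaraes}.
\end{remark}

\section{Conclusion}
We proved an exact twisting theorem for families of curves in $\R^4$, and used it to immerse a half-infinite box of $\Hy^n$ in $\R^{2n}$ in such a way that one linear form separates all double points. Two folds then gave proper embeddings of a half-space in $\R^{2n+1}$ and of the whole space in $\R^{2n+2}$. Together with Cartan's theorem, this shows that the least dimension $q(n)$ in which $\Hy^n$ has a proper smooth isometric embedding satisfies
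\begin{equation*}
 2n-1\leq q(n)\leq2n+2 .
\end{equation*}

Gromov's conjecture remains open for $n\geq3$. Each of our two extra coordinates has its own role: one separates the sheets of the immersion, and the other bounds the horospherical range. We do not know whether either can be dispensed with. Analyticity would also require a different construction, since our circles vanish identically outside bounded intervals.

\appendix
\section{Tameness}
\label{appendix}
The domain $K$ of Section~\ref{sec:nm} has corners, so we explain how it fits in the framework of \cite{hamilton}.

\paragraph{The space.} Let $\hat K=[\tau_0,\tau_1]\times(\R/4\Z)\times\T$, a compact manifold with boundary that contains $K$. The space $\hat\E$ of smooth functions on $\hat K$ that are flat on the boundary is tame \cite[Part II, Corollary 1.3.8]{hamilton}. Apply Seeley's extension \cite{seeley} in the variable $x$ at $x=\pm1$, followed by a cut-off. This gives a linear map $C^\infty(K)\to C^\infty(\hat K)$ that is bounded in each $C^k$ norm and is a right inverse of the restriction. It acts on each slice $\{\tau=\text{const}\}$ separately and commutes with $\partial_\tau$, so it sends $\E$ to $\hat\E$. Thus $\E$ is a tame direct summand of $\hat\E$, and it is tame \cite[Part II, Section 1.3]{hamilton}. So are the finite products $\R\times\E^j$.

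\paragraph{The maps.} Extending in $\tau$ as well shows that the interpolation inequalities between $C^k$ norms hold on $K$. Hence the usual estimates for products and compositions hold there \cite[Part II, Section 2.2]{hamilton}, and the following operations on $C^\infty(K)$ are smooth tame:
\begin{itemize}
 \item partial derivatives, the mean in $\theta$, the operator $I$, and integration in $x$ from $0$, which are linear and lose at most one derivative;
 \item products;
 \item composition with a fixed smooth function, on the open set of maps whose values lie in its domain, in particular the exponential and the inversion of matrices.
\end{itemize}
Compositions of smooth tame maps are smooth tame. The map $\Phi$ and the right inverse of Lemma~\ref{lemma:inverse} are finite compositions of these operations, with $\varepsilon$ regarded as a constant function. Since $\E$ is a closed subspace of $C^\infty(K)$ with the induced norms, they remain smooth tame as maps between the spaces used in Section~\ref{sec:twist}.

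\end{document}
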